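# The compressible Euler equations from the Bose gas: the whole dilute regime, and hard spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the compressible Euler equations, with pressure given by the scattering length, from the Schrödinger dynamics of $N$ bosons in $\mathbb R^3$. Chong, Shen and Zhang did this for bounded potentials when the semiclassical parameter $\varepsilon$ is at least a negative power of $\log N$. For regular repulsive potentials we need only $\varepsilon\to0$ and $N\varepsilon^3\to\infty$. This is the whole dilute regime, and it allows $N\to\infty$ at fixed density before the dilute limit. For arbitrary radial repulsive potentials of finite range, including hard spheres, we need $\varepsilon\ge N^{-1/6+}$. The only condition on the initial state is small modulated energy.

## 1. Setting and results

### 1.1 The model

Let $v:\mathbb R^3\to[0,\infty]$ be measurable, radial, and zero for $|z|>b$. Put $v_{jk}=v(x_j-x_k)$, $V=\sum_{j<k}v_{jk}$, and
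$$\mathcal E[\Psi]=\int_{\mathbb R^{3N}}\tfrac12|\nabla\Psi|^2+V|\Psi|^2,\qquad \mathcal F=\{\Psi\in H^1:\mathcal E[\Psi]<\infty\}.$$
Let $H$ be the self-adjoint operator of this closed form, acting in the $L^2$-closure of $\mathcal F$. We consider normalized, permutation-symmetric solutions $\Psi(t)\in\mathcal F$ of
$$i\varepsilon\partial_t\Psi=\varepsilon^2H\Psi.\tag{1}$$

Let $a>0$ be the scattering length of $v$. By [7, Appendix C] there is a radial $f$, with $0\le f\le1$, that solves $-\Delta f+vf=0$ in the form sense and satisfies
$$f=1-a/|z|\quad(|z|\ge b),\qquad \int|\nabla f|^2+vf^2=4\pi a.$$
Set
$$g_N=4\pi aN\varepsilon^2,\qquad \theta=\frac1{4\pi a}\int|\nabla f|^2\in[a/b,1].$$
For hard spheres, $a=b$ and $\theta=1$.

The mass, momentum and energy densities are the following integrals over $x_2,\dots,x_N$:
$$\rho_N=\int|\Psi|^2,\quad J_N=\varepsilon\operatorname{Im}\int\bar\Psi\nabla_1\Psi,\quad E_N^{\rm kin}=\frac{\varepsilon^2}2\int|\nabla_1\Psi|^2,\quad E_N^{\rm int}=\frac{\varepsilon^2}2\int\sum_{k\ne1}v_{1k}|\Psi|^2.$$

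Fix $g>0$ and a solution on $[0,T]\times\mathbb R^3$ of
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_tu+u\cdot\nabla u+g\nabla\rho=0.\tag{2}$$
We assume $\rho,u\in C([0,T];C_b^2)$, $u\in L^\infty_tL^2_x$, $\rho\ge0$ and $\int\rho=1$. This includes the solutions considered in [1]. Put
$$D_j=\nabla_j-\frac i\varepsilon u(t,x_j),\qquad e_j=\tfrac12|D_j\Psi|^2+\tfrac12\sum_{k\ne j}v_{jk}|\Psi|^2.$$
The modulated energy is
$$\mathcal M(t)=\varepsilon^2\int e_1-g\int\rho\rho_N+\frac g2\int\rho^2.\tag{3}$$

### 1.2 Previous results

To my knowledge, the best previous derivation of (2) with the scattering length in the pressure is that of Chong, Shen and Zhang [1, Theorem 1.1]. They take
$$v=\lambda(N\varepsilon^2)^2v_0(N\varepsilon^2\,\cdot),\qquad \lambda=(\log N)^\alpha,\quad 0\le\alpha<1,$$
with $v_0$ bounded. Their data are Bogoliubov states in Fock space, and they require
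$$N\gtrsim\exp\big(\varepsilon^{-100/(1-\alpha)}\big).$$
They pose polynomial dependence of $\varepsilon$ on $N$ as an open problem, and they do not treat the hard-core potential itself.

Weak potentials $\varepsilon^2v=N^{3\beta-1}v_0(N^\beta\cdot)$ with $\beta<1$ give the Born constant $g=\int v_0$. They were treated by Chen, Shen, Wu and Zhang [2] and by Chen, Shen and Zhang [3]. The latter paper assumes a second-moment bound on the energy and a polynomial restriction that implies $\varepsilon\gg N^{-1/40}$. Other related results concern Coulomb interactions [4], fermions under unproved hypotheses on the dynamics [5], and Hartree dynamics at high density and weak coupling [6].

### 1.3 The new result

Fix $\Lambda\ge1$ and $\kappa>0$. We assume $0<\varepsilon\le1$, $b\le\Lambda a$, and **one** of the following.

**(A)** The potential $v$ is locally Lipschitz on $\mathbb R^3\setminus\{0\}$, satisfies $|z||\nabla v|\le\Lambda(v+b^{-2})$, and satisfies $v\ge(\Lambda b^2)^{-1}$ for $|z|\le b/\Lambda$.

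**(B)** $N\varepsilon^6\ge N^\kappa$. There is no further condition on $v$.

Condition (A) holds for all rescalings $b^{-2}v_0(\cdot/b)$ of a Lipschitz potential with $v_0(0)>0$. It also allows inverse-power singularities at the origin. Define
$$\eta=(N\varepsilon^3)^{-1/10},\qquad \delta=\varepsilon^2+\eta+|g_N-g|+\begin{cases}0&\text{in case (A)},\\ (N\varepsilon^6)^{-1/4}&\text{in case (B)},\end{cases}$$
and $\Theta=\max(\mathcal M(0),0)+\delta$.

**Theorem 1.** There are $c,C>0$, depending only on $g,T,\Lambda,\kappa$ and $(\rho,u)$, with the following property. If $\delta\le c$ and $\mathcal M(0)\le1$, then for all $t\in[0,T]$,
$$-C\delta\le\mathcal M(t)\le C\Theta,\tag{4}$$
$$\begin{aligned}\|\rho_N-\rho\|_{L^1+L^2}&+\|J_N-\rho u\|_1+\big\|E_N^{\rm kin}-\tfrac12\rho|u|^2-\theta\tfrac g2\rho^2\big\|_1\\&+\big\|E_N^{\rm int}-(1-\theta)\tfrac g2\rho^2\big\|_1\le C\Theta^{1/2},\end{aligned}\tag{5}$$
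$$\|\rho_N-\rho\|_2^2\le C(\Theta+\eta^{1/2}\varepsilon^{-3}).\tag{6}$$

Suitable data exist throughout this range, also for flows with vorticity.

**Proposition 2.** Suppose $\sqrt{\rho(0)}\in H^1$ and $\delta$ is small. Then there are initial states with $\mathcal M(0)\le C(\varepsilon^{2/3}+\delta)$. If $u(0)$ is a gradient, there are initial states with $\mathcal M(0)\le C\delta$.

**The whole dilute regime.** The gas parameter is $Na^3\asymp(N\varepsilon^3)^{-2}$, so $\eta\to0$ says exactly that the gas is dilute.

To see this in microscopic units, fix a potential satisfying (A), with scattering length $a_0$. Consider $N$ particles on a length scale $L$, with density $\varrho=N/L^3$. Rescaling gives (1) with
$$g_N=1,\qquad \varepsilon=(4\pi a_0\varrho)^{-1/2}L^{-1},\qquad \eta\asymp(\varrho a_0^3)^{1/20}.$$
Hence one may let $N,L\to\infty$ at fixed density, and only afterwards let $\varrho a_0^3\to0$. At a fixed positive gas parameter the pressure $g\rho^2/2$ is not expected to be exact, because of the Lee–Huang–Yang correction [11].

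**Hard spheres.** Case (B) contains hard spheres. It also contains every potential in [1, Theorem 1.1], with any $\lambda\in[1,\infty]$. For these, $|g_N-g|$ is the scattering-length error that appears in [1]. Under the restriction of [1], the terms $\eta$, $(N\varepsilon^6)^{-1/4}$ and $\eta^{1/2}\varepsilon^{-3}$ are bounded by negative powers of $N$. They replace the error $1/\log N$ there. (The internal energies in [1] are printed with twice our coefficient. The value $g\rho^2/2$ is the one consistent with (2).)

**Variable particle number.** Estimate (5) passes to Fock states. In the $n$-particle sector put $\delta_n=\delta+\min(1,|n/N-1|)$ and $\Theta_n=\mathcal M_n(0)+C'\delta_n$. By (4), $\Theta_n\ge\delta_n$ if $C'$ is large. The left side of (5) is at most $C(\Theta_n^{1/2}+\Theta_n)$. This follows from Theorem 1 when $\Theta_n$ is small, and from energy conservation otherwise. Now average over $n$ and use Jensen's inequality.

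**What is not proved.** Hard spheres with $N^{-1/3}\ll\varepsilon\lesssim N^{-1/6}$ are not covered. Neither are the weak potentials of [2, 3], for which $a\ll b$. Bose–Einstein condensation is neither assumed nor proved.

### 1.4 Method

We use the modulated energy method [10] at the many-body level, as in [3, 4], and do not pass through the Gross–Pitaevskii equation. The static estimates follow ideas of Dyson [8] and Lieb and Yngvason [9].

The main difficulty is that a perturbation of the pair correlation changes the energy quadratically but the stress linearly. We show that the linear term is, up to a small error, the time derivative of a small observable. Correcting a Gronwall functional for correlations is in the spirit of Pickl [12]. For rough potentials we also modify the velocity field so that interacting particles move together.

## 2. Isolated pairs

We write $\mathbb P,\mathbb E$ for probability and expectation under $|\Psi|^2$. The symbol $O_1(h)$ denotes a function on $\mathbb R^3$ with $L^1$ norm at most $Ch$. Sesquilinear forms are antilinear in the first argument.

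Since $\mathcal M(0)\le1$ and energy is conserved, we have at all times
$$\varepsilon^2N^{-1}\mathcal E[\Psi]+\varepsilon^2\int e_1\le C.$$
Put $R=\varepsilon\eta^4$ and $\gamma=\varepsilon^2(N-1)/2$. Then
$$a\asymp b\asymp\varepsilon\eta^{10},\qquad NR^3=\eta^2,\qquad N^{-1}\le\eta,\qquad 4\pi a\gamma=\tfrac g2+O(\delta).\tag{7}$$
We take $c$ so small that $R\ge10b$.

Let $r_j=\min_{k\ne j}|x_j-x_k|$ and $\mathcal N_r=\#\{j:r_j\le r\}$. Let $h(s)=0$ for $s\le2$ and $h(s)=1$ for $s\ge3$, with $h$ linear in between. Define
$$\chi_{jk}=h\Big(R^{-1}\min_{l\ne j,k}\Big|x_l-\frac{x_j+x_k}2\Big|\Big),\qquad w_{jk}=\chi_{jk}\mathbf 1_{|x_j-x_k|<R},\qquad w_j=\sum_{k\ne j}w_{jk}.$$
If $w_{jk}>0$, every other particle is farther than $3R/2$ from both $x_j$ and $x_k$. Such pairs are therefore disjoint, and their midpoints are $3R/2$-separated. Moreover,
$$0\le w_j\le1,\qquad w_j=w_k=\chi_{jk}\quad\text{whenever }|x_j-x_k|<R.\tag{8}$$
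Finally, put $\tilde e_j=e_j+b^{-2}\mathbf 1_{r_j\le3b}|\Psi|^2$.

**Lemma 3.** (i) For $\Phi\in\mathcal F$ and $r\ge b$, we have $\int\mathcal N_r|\Phi|^2\le Cr^3a^{-1}\mathcal E[\Phi]$. In particular, $\mathbb P(r_1\le r)\le CNr^3$.

(ii) We have $\int\tilde e_1\le C\int e_1$ and $\int(1-w_1)\tilde e_1\le C\int(1-w_1+b/R)e_1$.

*Proof.* Let $r\ge2b$, and let $\psi_r$ be the mean of $\psi$ over $\partial B_r$. The scattering equation gives
$$\int_{B_r}\nabla f\cdot\nabla\psi+vf\psi=4\pi a\psi_r.$$
Cauchy–Schwarz and the Poincaré inequality for $\psi-\psi_r$ then give
$$\int_{B_r}|\psi|^2\le C\frac{r^3}a\int_{B_r}|\nabla\psi|^2+v|\psi|^2.\tag{9}$$

Now let $r\ge b$. Fix all particles except $j$, and choose a maximal $r$-separated subset of them. The balls of radius $2r$ about these points cover $\{x_j:r_j\le r\}$ with bounded overlap. Applying (9) on each ball and summing over $j$ proves (i).

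For (ii), take $r=3b$, apply (9) to $|\Psi|$, and use $|\nabla_1|\Psi||\le|D_1\Psi|$. By (8), $w_1$ oscillates by at most $Cb/R$ on each ball. ∎

For the pair $(1,2)$ use the coordinates
$$z=x_1-x_2,\quad y=\tfrac12(x_1+x_2),\quad \hat X=(x_3,\dots,x_N),\quad Z=(y,\hat X).$$
Write $\psi=\Psi(\cdot,Z)$ and $\chi=\chi_{12}$. Note that $\chi$ depends only on $Z$. Let
$$q[\psi]=\int_{B_R}|\nabla\psi|^2+v|\psi|^2.$$

Fix a radial $\chi_0\in C_c^\infty(B_1;[0,1])$ equal to $1$ on $B_{1/2}$, and set $F=1-(1-f)\chi_0(\cdot/R)$. Then $(-\Delta+v)F=4\pi a\omega$, where $\omega=R^{-3}\omega_0(\cdot/R)$. Here $\omega_0$ is a fixed real smooth function of integral one, supported in $\frac12\le|z|<1$. Define $\beta(Z)=\int\omega\psi\,dz$. Then
$$q(F,\psi)=4\pi a\beta,\qquad q[F]=4\pi a(1+O(a/R)),\qquad a|\beta|^2\le Cq[\psi].\tag{10}$$
With $\psi^\perp=\psi-\beta F$, it follows that
$$q[\psi]=q[\psi^\perp]+4\pi a|\beta|^2(1+O(a/R)).\tag{11}$$

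## 3. Coercivity

Put $D_y=D_1+D_2$ and $D_z=\frac12(D_1-D_2)$. Define
$$m(y)=\int\chi|\beta|^2d\hat X,\qquad \Pi=\frac g2(m-2\rho\rho_N+\rho^2),$$
$$\mathcal D=\varepsilon^2\int(1-w_1)e_1+\frac\gamma4\int w_{12}|D_y\Psi|^2+\gamma\int\chi\,q[\psi^\perp]\,dZ.$$

By symmetry,
$$\varepsilon^2\int w_1e_1=\gamma\int w_{12}\big(\tfrac14|D_y\Psi|^2+|D_z\Psi|^2+v_{12}|\Psi|^2\big).$$
For $|z|<R$ we have $D_z=\nabla_z+O(R/\varepsilon)$. Since $\gamma\int w_{12}|\Psi|^2\le\varepsilon^2$, replacing $D_z$ by $\nabla_z$ costs $O(R)$. Thus (7) and (11) give
$$\gamma\int\chi\,q[\psi]\,dZ+\int m\le C,\qquad \mathcal M=\mathcal D+\int\Pi+O(\delta).\tag{12}$$

Partition $\mathbb R^3$ into cubes $Q$ of side $\ell=\varepsilon\eta^3$, so that $N\ell^3=\eta^{-1}$. Let $n_Q$ be the number of particles in $Q$, and put $M=\eta^{-2}$. Define a random step function by
$$\nu=\frac{n_Q\mathbf 1_{n_Q\le M}}{N\ell^3}\quad\text{on }Q.$$

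**Lemma 4.** We have $\rho_N=\mathbb E\nu+O_1(\eta)$ and $m\ge\mathbb E\nu^2+O_1(\eta)$.

*Proof.* Since $\|\nabla\rho_N\|_1\le C/\varepsilon$, the density $\rho_N$ differs from its cube averages by $O_1(\ell/\varepsilon)$.

Divide each $Q$ into at most $M/2$ subcubes of diameter $r\asymp\ell M^{-1/3}$. If $n_Q>M$, at least half of the particles in $Q$ have $r_j\le r$. By Lemma 3,
$$N^{-1}\mathbb E\sum_Qn_Q\mathbf 1_{n_Q>M}\le CNr^3\le C\eta.$$
This proves the first claim.

For the second, let $G_Q$ be the set of $\hat X$ with at most $M-2$ points in $Q$. Let $c_Q(\hat X)$ be the mean of $\Psi$ over $(x_1,x_2)\in Q^2$, and put
$$\Delta_Q=\int_{G_Q}\int_{Q^2}|\Psi-c_Q|^2.$$
The Poincaré inequality and symmetry give
$$\sum_Q\Delta_Q\le C\ell^2\sum_Q\int\mathbf 1_{x_1,x_2\in Q,\ n_Q\le M}|\nabla_1\Psi|^2\le\frac{C\ell^2M}{N\varepsilon^2}=C\eta^2R^3.$$
For $y\in Q$ set $\beta_0(y,\hat X)=c_Q\mathbf 1_{G_Q}$. Then, for $y\in Q$,
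$$\int|\beta_0|^2d\hat X+\ell^{-6}\Delta_Q=\frac{\mathbb E[n_Q(n_Q-1)\mathbf 1_{n_Q\le M}]}{N(N-1)\ell^6}\ge\mathbb E\nu^2-\eta\,\mathbb E\nu.$$
Hence $\int|\beta_0|^2d\hat X\ge\mathbb E\nu^2+O_1(\eta)$.

Let $\Omega$ be the set of $(y,\hat X)$ such that $\hat X\in G_Q$ for the cube $Q\ni y$, and $y$ has distance at least $3R$ from $\partial Q$ and from $x_3,\dots,x_N$. On $\Omega$ we have $\chi=1$. Since $\int\omega=1$,
$$\|\mathbf 1_\Omega(\beta-\beta_0)\|_2^2\le\|\omega\|_2^2\sum_Q\Delta_Q\le C\eta^2.$$
By (12), both $\mathbf 1_\Omega\beta$ and $\mathbf 1_\Omega\beta_0$ are therefore bounded in $L^2$.

For $\hat X\in G_Q$, the fraction of $y\in Q$ excluded from $\Omega$ is at most $C(R/\ell+MR^3/\ell^3)\le C\eta$. As $\beta_0$ is constant in $y\in Q$, this gives $\|\mathbf 1_{\Omega^c}\beta_0\|_2^2\le C\eta$. We conclude that
$$m\ge\int\mathbf 1_\Omega|\beta|^2d\hat X=\int|\beta_0|^2d\hat X+O_1(\eta).\qquad∎$$

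Lemma 4 implies $\Pi\ge\frac g2\mathbb E(\nu-\rho)^2+O_1(\eta)$. Combined with (12), this gives
$$\mathcal D+\|\Pi\|_1+\mathbb E\|\nu-\rho\|_2^2\le C(\mathcal M+C\delta).\tag{13}$$
In particular, the lower bound in (4) holds.

## 4. The virial identity

We have $\Psi\in C(\mathbb R;\mathcal F)\cap C^1(\mathbb R;\mathcal F^*)$. So if $K$ and $K^*$ are bounded on both $L^2$ and $\mathcal F$, then
$$\frac d{dt}\langle\Psi,K\Psi\rangle=i\varepsilon\big(\mathcal E(\Psi,K\Psi)-\mathcal E(K^*\Psi,\Psi)\big).\tag{14}$$
Taking $K$ to be a multiplication operator gives $\partial_t\rho_N+\operatorname{div}J_N=0$.

Let $U$ be a $C^2$ vector field with bounded first and second derivatives, and let $X_s$ be its flow. Call $U$ *admissible* if one of the following holds.

- $V\circ X_s=V$ for all $s$. In this case we define $U\cdot\nabla V=0$.
- $V$ is locally Lipschitz off a closed, flow-invariant null set, and $|U\cdot\nabla V|\le C_U(1+V)$.

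**Lemma 5.** If $U$ is bounded and admissible, then
$$\frac d{dt}\operatorname{Im}\int\bar\Psi\,U\cdot\nabla\Psi=\varepsilon S_U[\Psi],$$
where
$$S_U[\Psi]=\int\operatorname{Re}\nabla\bar\Psi\cdot(\nabla U)\nabla\Psi+\tfrac12\nabla\operatorname{div}U\cdot\operatorname{Re}(\bar\Psi\nabla\Psi)-(U\cdot\nabla V)|\Psi|^2.$$

*Proof.* Consider the unitary group $T_s\Phi=(\det\nabla X_s)^{1/2}\Phi\circ X_s$. A change of variables gives
$$\mathcal E_s[\Phi]:=\mathcal E[T_s\Phi]=\int\tfrac12|A_s\nabla\Phi+d_s\Phi|^2+(V\circ X_{-s})|\Phi|^2.$$
Here $(A_s-1)/s\to\nabla U$ and $d_s/s\to\frac12\nabla\operatorname{div}U$, pointwise and boundedly.

The quotient $(V\circ X_{-s}-V)/s$ tends to $-U\cdot\nabla V$ almost everywhere on $\{V<\infty\}$. By Gronwall's inequality it is bounded by a multiple of $1+V$. Thus $T_s$ is uniformly bounded on $\mathcal F$ for $|s|\le1$. By dominated convergence,
$$s^{-1}(\mathcal E_s-\mathcal E)(\cdot,\Psi)\to S_U(\cdot,\Psi)\quad\text{in }\mathcal F^*.$$
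Also $T_{-s}\Psi\rightharpoonup\Psi$ in $\mathcal F$. By (14),
$$\frac d{dt}\langle\Psi,(T_s-1)\Psi\rangle=i\varepsilon(\mathcal E_s-\mathcal E)(T_{-s}\Psi,\Psi).$$
Integrate in $t$, divide by $s$, and let $s\to0$. ∎

For time-dependent $U$, the product rule adds the term $\operatorname{Im}\int\bar\Psi\,\partial_tU\cdot\nabla\Psi$. We now choose $U=(U_1,\dots,U_N)$, and write $U_j=u(t,x_j)+W_j$.

**Case (A).** Take $W=0$. Then $U$ is admissible. For uniform notation, put $p\equiv0$ and $\mathcal B=\emptyset$.

**Case (B).** Let $p(z)=p_0(|z|/b)$, where $p_0$ is smooth, takes values in $[0,1]$, equals $1$ on $[0,2]$, and vanishes on $[3,\infty)$. Given a configuration, form a random graph on $\{1,\dots,N\}$ by including each edge $jk$ independently with probability $p(x_j-x_k)$. Let $U_j$ be the expected average of $u(t,x_k)$ over the connected component of $j$.

The field $U$ is permutation-equivariant, linear in $u$, and affine in each edge probability. If $|x_j-x_k|\le2b$, then $U_j=U_k$. Hence the flow preserves $V$, and $U$ is admissible. All terms containing $\nabla v$ below are absent in this case.

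A *cluster* is a connected component for the relation $|x_j-x_k|\le3b$. Put $k_0=\lceil50/\kappa\rceil$, and let $\mathcal B$ be the set of configurations having a cluster of more than $k_0$ particles. The definition of $U$ gives three properties.

- **(U1)** Locally, $W_j$ depends only on the particles in the cluster of $j$. It vanishes if that cluster is $\{j\}$. If the cluster is $\{1,2\}$, then $W_1=-W_2=\frac12p(z)(u(x_2)-u(x_1))$.
- **(U2)** Off $\mathcal B$, we have $|\partial^nW_j|\le Cb^{1-n}$ for $n=0,1,2$, and $|\partial_tW_j|\le Cb$. Indeed, $u$ and $\partial_tu$ oscillate by $O(b)$ on each cluster.
- **(U3)** Everywhere, $U_j$, $\partial_tU_j$, and the partial derivatives of $U_j$ of order at most two are $O(N^4)$. Indeed, each coordinate enters fewer than $N$ edge probabilities, and $b^{-1}\le CN$.

## 5. The stress of an isolated pair

Let $A$ be a real $3\times3$ matrix with $|A|\le C$. Put $Y(z)=(1-p(z))Az$ and
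$$\tau_A[\psi]=\int_{B_R}2\operatorname{Re}\nabla\bar\psi\cdot(\nabla Y)\nabla\psi+\nabla\operatorname{div}Y\cdot\operatorname{Re}(\bar\psi\nabla\psi)-(Y\cdot\nabla v)|\psi|^2.$$
By (9) with $r=3b$, we have $|\tau_A[\psi]|\le Cq[\psi]$ in both cases. Define
$$\xi_A=Y\cdot\nabla F+\tfrac12(\operatorname{div}Y-\operatorname{tr}A)F.$$
This function is real, linear in $A$, and compactly supported in $B_R$. Since $|\xi_A|\le C(|z||\nabla F|+\mathbf 1_{|z|\le3b})$, we have $\|\xi_A\|_2\le CaR^{1/2}$.

**Lemma 6.** We have $q[\xi_A]<\infty$, and
$$\tau_A[\psi]=4\pi a|\beta|^2\operatorname{tr}A+2\operatorname{Re}\big(\bar\beta\,q(\xi_A,\psi)\big)+O\big(q[\psi^\perp]+\eta^3q[\psi]\big).\tag{15}$$

*Proof.* The field $Y$ is admissible for $v$. Let $T_s$ be its unitary group on $L^2(\mathbb R^3)$, and put $q_s=q(T_s\cdot,T_s\cdot)$. Set $F_s=e^{-s\operatorname{tr}A/2}T_sF$. For small $s$, this function equals $1$ near $\partial B_R$ and outside $B_R$.

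Extend $\psi$ to $H^1(\mathbb R^3)$. All integrands below are supported in $B_R$. Since $Y=Az$ near $\operatorname{supp}\omega$, (10) gives
$$q(F_s-F,\psi)=e^{-s\operatorname{tr}A/2}(q_s-q)(F,T_{-s}\psi)+4\pi a\int\big(\omega(e^{sA}z)-\omega(z)\big)\psi.$$
Divide by $s$. As in Lemma 5, the right side is bounded by a multiple of $q[\psi]^{1/2}$, uniformly in $s$. It converges to $\tau_A(F,\psi)+4\pi a\int(Az\cdot\nabla\omega)\psi$.

Thus $(F_s-F)/s$ is bounded in the $q$-norm. It converges to $\xi_A$ in $L^2$, and hence weakly in the $q$-norm. After an integration by parts,
$$\tau_A(F,\psi)=q(\xi_A,\psi)+4\pi a\beta\operatorname{tr}A+4\pi a\int\omega\,Az\cdot\nabla\psi.$$
The last term is $O(aR^{-1/2}q[\psi]^{1/2})$.

Take $\psi=F$. Since $q(\xi_A,F)=4\pi a\int\omega\,Az\cdot\nabla F=O(a^2/R)$, we get
$$\tau_A[F]=4\pi a\operatorname{tr}A+O(a^2/R).$$
Insert these two formulas into the identity
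$$\tau_A[\psi]=\tau_A[\psi^\perp]+2\operatorname{Re}\big(\bar\beta\,\tau_A(F,\psi)\big)-|\beta|^2\tau_A[F].$$
The claim follows from $a|\beta|^2\le Cq[\psi]$ and $a/R\asymp\eta^6$. ∎

From now on, $A=A(t,y)$ is the Jacobian matrix of $u$ at $y$. The next lemma disposes of the middle term in (15).

**Lemma 7.** For $0\le t_1\le T$,
$$\Big|\int_0^{t_1}\gamma\operatorname{Re}\int\chi\,\bar\beta\,q(\xi_A,\psi)\,dZ\,dt\Big|\le C\eta^3.$$

*Proof.* By linearity we treat one entry $A_{\mu\mu'}$ at a time. Let $\xi$ correspond to the associated matrix unit. Put
$$\varphi(t,Z)=\chi A_{\mu\mu'}(t,y),\qquad \alpha(Z)=\int\xi\psi\,dz,\qquad K\Psi=\varphi\,(\omega\alpha-\xi\beta).$$
Then $K^*=-K$ and $\langle\Psi,K\Psi\rangle=2i\operatorname{Im}\int\varphi\bar\beta\alpha$.

On $\{w_{12}>0\}$ we have $V=v(z)+V'(\hat X)$. Since $\varphi$ is Lipschitz and $q[\xi],q[\omega]<\infty$, the operator $K$ is bounded on $\mathcal F$.

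Apply (14), whose right side is now $2i\varepsilon\operatorname{Re}\mathcal E(K\Psi,\Psi)$. In $\mathcal E(K\Psi,\Psi)$, the contribution of $V'$ is purely imaginary. So is the contribution of the $Z$-derivatives that do not fall on $\varphi$. We obtain
$$\begin{aligned}\frac1\varepsilon\frac d{dt}\operatorname{Im}\int\varphi\bar\beta\alpha={}&-\operatorname{Re}\int\varphi\bar\beta\,q(\xi,\psi)+\frac1\varepsilon\operatorname{Im}\int\partial_t\varphi\,\bar\beta\alpha\\&+\operatorname{Re}\int\Big[\varphi\bar\alpha\,q(\omega,\psi)+\sum_{l\in\{y,3,\dots,N\}}c_l\nabla_l\varphi\cdot(\bar\alpha\nabla_l\beta-\bar\beta\nabla_l\alpha)\Big],\end{aligned}\tag{16}$$
where $c_y=\frac14$ and $c_l=\frac12$ otherwise.

We multiply (16) by $\gamma$ and use
$$\|\xi\|_2\big(\|\omega\|_2+R\|\nabla\omega\|_2\big)\le\frac{Ca}R,\qquad \gamma\int_{w_{12}>0}|\Psi|^2\le\varepsilon^2\mathbb P(r_1\le R)\le C\varepsilon^2\eta^2.$$
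The boundary terms in time and the $\partial_t\varphi$ term are then $O(\varepsilon\eta^2a/R)$.

For the last line of (16), note that $|\nabla_Z\varphi|\le C/R$ and that $\nabla_Z\varphi=0$ almost everywhere on $\{\chi=0\}$. For $l\ge3$, $\nabla_l\varphi$ vanishes unless $|x_l-y|\le3R$. Any particle lies within $3R$ of only boundedly many midpoints of pairs with $w_{jk}>0$. By symmetry,
$$\gamma\int_{w_{12}>0}\Big(|\nabla_1\Psi|^2+|\nabla_2\Psi|^2+\sum_{l\ge3}\mathbf 1_{|x_l-y|\le3R}|\nabla_l\Psi|^2\Big)\le\frac{C\varepsilon^2}N\|\nabla\Psi\|_2^2\le C.$$
Also $v\omega=0$. By Cauchy–Schwarz, $\gamma$ times the last line of (16) is at most $CaR^{-2}\varepsilon\eta\le C\eta^3$. ∎

## 6. The Gronwall estimate

**Proposition 8.** Suppose that
$$\sup_{t\in[0,T]}\int_{\mathcal B}|\Psi|^2+|\nabla\Psi|^2\le CN^{-10}.\tag{17}$$
Then $\mathcal M(t)\le C\Theta$ on $[0,T]$.

In case (A), hypothesis (17) is vacuous.

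*Proof.* In case (B), (U3) bounds each integrand involving $U$ or $W$ below by $CN^8(|\Psi|^2+|\nabla\Psi|^2)$. So the set $\mathcal B$ contributes only $O(\eta)$.

**Step 1: the time derivative.** Let $I=\varepsilon N^{-1}\operatorname{Im}\int\bar\Psi\,W\cdot\nabla\Psi$. By (U2), $I=O(\eta)$, and the same holds with $\partial_tW$ in place of $W$. Define
$$\mathfrak s_j=\operatorname{Re}\sum_k\overline{D_j\Psi}\cdot(\nabla_jU_k)D_k\Psi+\tfrac12\nabla_j\operatorname{div}U\cdot\operatorname{Re}(\bar\Psi D_j\Psi)-\tfrac12\sum_{k\ne j}(U_j-U_k)\cdot\nabla v(x_j-x_k)|\Psi|^2.$$
We claim that
$$\frac d{dt}(\mathcal M-I)=-\varepsilon^2\int\mathfrak s_1+\int\Big(g\rho\rho_N-\frac g2\rho^2\Big)\operatorname{div}u+O(\eta).\tag{18}$$

To see this, write
$$\mathcal M-I=\frac{\varepsilon^2}N\mathcal E[\Psi]-\frac\varepsilon N\operatorname{Im}\int\bar\Psi\,U\cdot\nabla\Psi+\int\big(\tfrac12|u|^2-g\rho\big)\rho_N+\frac g2\int\rho^2.$$
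Differentiate using Lemma 5 and the continuity equation. Then replace $\nabla\Psi$ by $D\Psi$ in $S_U$. This affects only the first term of $S_U$.

For the $W$-part, (U1) and (U2) bound the resulting error by $C\,\mathbb P(r_1\le3b)^{1/2}+C\eta\le C\eta$. For the $u$-part there is the exact identity
$$\begin{aligned}\varepsilon^2\operatorname{Re}\int\nabla_1\bar\Psi\cdot(\nabla u)\nabla_1\Psi={}&\varepsilon^2\operatorname{Re}\int\overline{D_1\Psi}\cdot(\nabla u)D_1\Psi\\&+\int\big(u\cdot\nabla u+\tfrac12\nabla|u|^2\big)\cdot J_N-\int u\cdot(u\cdot\nabla u)\,\rho_N.\end{aligned}$$
By (2), the total coefficient of $J_N$ is $-(\partial_tu+u\cdot\nabla u+g\nabla\rho)=0$. The total coefficient of $\rho_N$ is
$$u\cdot(\partial_tu+u\cdot\nabla u)-g\partial_t\rho=g\rho\operatorname{div}u.$$
Finally, $\frac d{dt}\int\rho^2=-\int\rho^2\operatorname{div}u$. This proves (18).

**Step 2: particles outside isolated pairs.** Off $\mathcal B$ we have the pointwise bound
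$$\sum_j(1-w_j)|\mathfrak s_j|\le C\sum_j(1-w_j)\big(\tilde e_j+|\Psi|^2\big).\tag{19}$$
In case (B) this follows from (U1) and (U2), because $w_j$ is constant on each cluster by (8).

In case (A) only the force term needs an argument. It is at most
$$C\sum_{k\ne j}\big(v_{jk}+b^{-2}\mathbf 1_{|x_j-x_k|\le b}\big)|\Psi|^2.$$
We use the usual superstability count. Partition space into cubes of diameter $b/\Lambda$, and let $n_j$ be the number of particles in the cube containing $x_j$. Then
$$n_j\le1+\Lambda b^2\sum_{k\ne j}v_{jk},\qquad \sum_{k:|x_j-x_k|\le b}\frac1{n_k}\le C.$$
The numbers $c_{jk}=(1-w_j)\mathbf 1_{|x_j-x_k|\le b}$ are symmetric in $j,k$ by (8). Since $2\le n_j/n_k+n_k/n_j$,
$$\sum_{j\ne k}c_{jk}\le\sum_{j\ne k}c_{jk}\frac{n_j}{n_k}\le C\sum_j(1-w_j)\mathbf 1_{r_j\le b}\,n_j.$$
This proves (19). By Lemma 3(ii),
$$\varepsilon^2\int(1-w_1)|\mathfrak s_1|\le C(\mathcal D+\delta).\tag{20}$$

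**Step 3: isolated pairs.** By symmetry, $\varepsilon^2\int w_1\mathfrak s_1=\gamma\int w_{12}(\mathfrak s_1+\mathfrak s_2)$. Where $w_{12}>0$, the fields $U_1,U_2$ depend only on $x_1,x_2$, and no other $U_l$ depends on $x_1,x_2$.

At such a configuration, replace $u$ by its affine Taylor polynomial at the midpoint. The Taylor remainder contributes $O(|z|^2)$ to $U_1,U_2$, $O(|z|)$ to their first derivatives, and $O(1)$ to their second derivatives. Hence $\mathfrak s_1+\mathfrak s_2$ changes by at most
$$CR(\tilde e_1+\tilde e_2)+C|\Psi|\big(|D_1\Psi|+|D_2\Psi|\big).$$
Integrated against $\gamma w_{12}$, this is at most $CR+C\varepsilon\,\mathbb P(r_1\le R)^{1/2}\le C\eta$.

For the affine field, $\frac12(U_1+U_2)$ is an affine function of $y$ with matrix $A$, and $U_1-U_2=Y(z)$. Replacing $D_z$ by $\nabla_z$ again costs $O(R)$. Therefore
$$\varepsilon^2\int w_1\mathfrak s_1=\frac\gamma2\operatorname{Re}\int w_{12}\overline{D_y\Psi}\cdot AD_y\Psi+\gamma\int\chi\,\tau_A[\psi]\,dZ+O(\eta).$$
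The first term is $O(\mathcal D)$. By Lemma 6, (7) and (12),
$$\varepsilon^2\int w_1\mathfrak s_1=\frac g2\int m\operatorname{div}u+2\gamma\operatorname{Re}\int\chi\bar\beta\,q(\xi_A,\psi)\,dZ+O(\mathcal D+\delta).\tag{21}$$

**Step 4: conclusion.** Insert (20) and (21) into (18), integrate in time, and apply Lemma 7. This gives
$$\mathcal M(t)\le\mathcal M(0)+C\delta+\int_0^t\Big(C\mathcal D-\int\Pi\operatorname{div}u\Big)dt'.$$
By (13), the integrand is at most $C(\mathcal M+C\delta)$. Gronwall's inequality completes the proof. ∎

## 7. Large clusters in case (B)

Define
$$\sigma^{-2}=(N\varepsilon^6)^{1/2}N\varepsilon^{-2},\qquad P=\mathbf 1(H\le\sigma^{-2}),\qquad \zeta=b/\sigma.$$
Then $\zeta\asymp(N\varepsilon^6)^{-1/4}\le\min(\delta,N^{-\kappa/4})$.

**Lemma 9.** Every normalized $\Phi\in\operatorname{Ran}P$ satisfies $\int_{\mathcal B}|\Phi|^2+|\nabla\Phi|^2\le CN^{-10}$.

*Proof.* For a real bounded Lipschitz function $G$ we have the localization identity
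$$\mathcal E[G\Phi]=\operatorname{Re}\langle G\Phi,GH\Phi\rangle+\tfrac12\|\Phi\nabla G\|_2^2.\tag{22}$$

**An Agmon-type bound.** Let $n=\sum_j(1-h(r_j/\sigma))$, so that $\mathcal N_{2\sigma}\le n\le\mathcal N_{3\sigma}$. A point is the nearest neighbour of only boundedly many others. Hence $|\nabla n|^2\le C\sigma^{-2}\mathcal N_{3\sigma}$ almost everywhere.

Take $G=e^{\zeta n}$, and let $\Gamma=\|GP\|<\infty$. Lemma 3(i) gives
$$\zeta\int\mathcal N_{3\sigma}|G\Phi|^2\le C\sigma^2\mathcal E[G\Phi].$$
So the last term in (22) is at most $C\zeta\,\mathcal E[G\Phi]$, and it can be absorbed. Since $H\Phi\in\operatorname{Ran}P$ and $\|H\Phi\|\le\sigma^{-2}$, we get $\mathcal E[G\Phi]\le2\sigma^{-2}\Gamma^2$. It follows that $\int\zeta n|G\Phi|^2\le C_1\Gamma^2$.

Split the integral $\|G\Phi\|^2$ according to whether $\zeta n\le2C_1$. This gives $\|G\Phi\|^2\le e^{4C_1}+\Gamma^2/2$. Taking the supremum over $\Phi$ shows that $\Gamma\le C$. In particular,
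$$\int(1+\mathcal N_{2\sigma})^{k_0}|\Phi'|^2\le C\zeta^{-k_0}\|\Phi'\|^2\qquad\text{for all }\Phi'\in\operatorname{Ran}P.\tag{23}$$

**Gaussian smoothing.** Write $\Phi=e^{-\sigma^2H}\Phi'$, with $\Phi'\in\operatorname{Ran}P$ and $\|\Phi'\|\le e$. Since $V\ge0$, we have $|\Phi|\le e^{\sigma^2\Delta/2}|\Phi'|$. For bounded $V$ this follows from the Trotter formula. In general it follows by truncating $V$, because increasing limits of closed forms give strong convergence of the semigroups [13]. By Jensen's inequality,
$$|\Phi|^2\le e^{\sigma^2\Delta/2}|\Phi'|^2.$$
The right side is the measure obtained from $|\Phi'|^2$ by giving the particles independent Gaussian displacements of variance $\sigma^2$.

Let $\mathcal B'$ be the event that some particle has $k_0$ others within distance $(3k_0+2)b$. Before displacement, each cube of side $\sigma$ contains at most $1+\mathcal N_{2\sigma}$ particles. After displacement, the expected number of particles in any given ball of radius $(3k_0+2)b$ is therefore at most $C\zeta^3(1+\mathcal N_{2\sigma})$. Independence, a union bound and (23) give
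$$\int_{\mathcal B'}|\Phi|^2\le CN\zeta^{3k_0}\int(1+\mathcal N_{2\sigma})^{k_0}|\Phi'|^2\le CN\zeta^{2k_0}\le CN^{-24}.$$

**The gradient.** Apply (22) with $G=(1-\operatorname{dist}(\cdot,\mathcal B)/b)_+$. This function equals $1$ on $\mathcal B$ and is supported in $\mathcal B'$. Since $\sigma^{-1}\le b^{-1}\le CN$,
$$\int_{\mathcal B}|\nabla\Phi|^2\le C\sigma^{-2}N^{-12}+Cb^{-2}N^{-24}\le CN^{-10}.\qquad∎$$

**Proof of (4) in case (B).** The function $\Psi'=P\Psi/\|P\Psi\|$ solves (1), and $\mathcal E[\Psi']\le\mathcal E[\Psi]$. Moreover,
$$\|\Psi-\Psi'\|^2\le C\sigma^2\mathcal E[\Psi]\le C\zeta^2.$$
Use primes for the quantities associated with $\Psi'$. Then $\|\rho_N-\rho_N'\|_1\le C\zeta$. An integration by parts gives $|\int u\cdot(J_N-J_N')|\le C\zeta$. Hence
$$\mathcal M(t)=\mathcal M'(t)+d+O(\zeta),\qquad d=\varepsilon^2N^{-1}\big(\mathcal E[\Psi]-\mathcal E[\Psi']\big)\ge0,$$
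and $d$ does not depend on time.

Sections 2–6 used $\mathcal M(0)\le1$ only through the energy bound, so they apply to $\Psi'$. In particular $\mathcal M'(0)\ge-C\delta$. At $t=0$ we therefore get $d\le C\Theta$ and $\mathcal M'(0)\le C\Theta$. Lemma 9 and Proposition 8 give $\mathcal M'(t)\le C\Theta$, and so $\mathcal M(t)\le C\Theta$. ∎

## 8. Convergence of the densities

By (4), (13) and Lemma 4,
$$\mathcal D+\|\Pi\|_1\le C\Theta,\qquad \rho_N-\rho=h_1+h_2,\quad \|h_1\|_1\le C\eta,\quad \|h_2\|_2^2\le C\Theta.$$

**Mass.** This decomposition gives the first bound in (5). By Sobolev's inequality, $\|\rho_N\|_3\le C\|\nabla\sqrt{\rho_N}\|_2^2\le C\varepsilon^{-2}$. Put $h_3=\min(|h_1|,|\rho_N-\rho|)$. Then $|\rho_N-\rho|\le|h_2|+h_3$, and
$$\|h_3\|_2^2\le\|h_3\|_1^{1/2}\|h_3\|_3^{3/2}\le C\eta^{1/2}\varepsilon^{-3}.$$
This proves (6).

**Momentum.** Insert $1=(1-w_1)+w_1$ and use Cauchy–Schwarz:
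$$\|J_N-\rho_Nu\|_1\le\varepsilon\int|\Psi||D_1\Psi|\le C\mathcal D^{1/2}+C\,\mathbb P(r_1\le R)^{1/2}\le C\Theta^{1/2}.$$
Also $(\rho_N-\rho)u=O_1(\Theta^{1/2})$, because $u\in L^2\cap L^\infty$.

**Energy.** First note that
$$m=\rho^2+\frac2g\Pi+2\rho(\rho_N-\rho)=\rho^2+O_1(\Theta^{1/2}).$$
Next,
$$E_N^{\rm kin}=u\cdot J_N-\tfrac12|u|^2\rho_N+\gamma\int w_{12}|D_1\Psi|^2dx_2\cdots dx_N+O_1(\mathcal D).$$
The first two terms sum to $\frac12\rho|u|^2+O_1(\Theta^{1/2})$. For $|z|<R$,
$$D_1\Psi=\beta\nabla F+\nabla\psi^\perp+\tfrac12D_y\Psi+O(R/\varepsilon)\Psi.$$
Hence $\gamma\int w_{12}|D_1\Psi-\beta\nabla F|^2\le C\Theta$. Up to $O_1(\Theta^{1/2})$, the third term therefore equals
$$\gamma\int m(x_1-z/2)|\nabla F(z)|^2dz=\theta\frac g2\rho^2+O_1(\Theta^{1/2}).$$
Here we used $\nabla\rho^2\in L^1$ and $\int|\nabla F|^2=4\pi a(\theta+O(a/R))$.

In the same way, $\gamma\int w_{12}v_{12}|\Psi-\beta F|^2\le\mathcal D$ and $\int vF^2=4\pi a(1-\theta)$ give
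$$E_N^{\rm int}=(1-\theta)\frac g2\rho^2+O_1(\Theta^{1/2}).$$
This completes the proof of Theorem 1. ∎

## 9. Proof of Proposition 2

All fields are evaluated at $t=0$. Let $\|\phi\|_2=1$ and $\|\phi\|_\infty+\varepsilon\|\nabla\phi\|_2\le C$. For $n\le N$, consider the normalized Jastrow states
$$\Psi_n=\mathcal Z_n^{-1/2}\prod_{j\le n}\phi(x_j)\prod_{j<k\le n}F(x_j-x_k).$$
We have
$$0\le F\le1,\qquad N\int(1-F^2)\le CNaR^2\le C\eta^8,\qquad \int|\nabla F|\le CaR.$$
The inequality $\prod_k(1-s_k)\ge1-\sum_ks_k$ gives $\mathcal Z_n\ge(1-C\eta^8)\mathcal Z_{n-1}$. So the one- and two-particle marginals of $|\Psi_n|^2$ are at most $1+C\eta^8$ times the corresponding products of $|\phi|^2$. In particular, $\rho_N=|\phi|^2+O_1(\eta^8)$.

Write
$$\Psi_N=(\mathcal Z_{N-1}/\mathcal Z_N)^{1/2}\,\phi(x_1)\prod_{k\ge2}F(x_1-x_k)\,\Psi_{N-1}(x_2,\dots,x_N).$$
Expand $\varepsilon^2\int e_1$, bounding the spare factors $F(x_1-x_k)$ by $1$. Up to a factor $1+C\eta^8$, the terms are bounded as follows.

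- The term with both derivatives on $\phi$ is at most $\frac12\|(\varepsilon\nabla-iu)\phi\|_2^2$.
- The terms with $|\nabla F|^2+vF^2$ total at most $\frac12\varepsilon^2Nq[F]\|\phi\|_4^4$, by Young's inequality.
- The terms with derivatives on two different factors $F$ total at most $C\varepsilon^2(NaR)^2\le C\eta^8$.
- The mixed terms total at most $C\varepsilon NaR\le C\eta^4$.

Therefore
$$\mathcal M(0)\le\tfrac12\|(\varepsilon\nabla-iu)\phi\|_2^2+\tfrac g2\big\||\phi|^2-\rho\big\|_2^2+C\delta.\tag{24}$$
If $u=\nabla S$, take $\phi=\sqrt\rho\,e^{iS/\varepsilon}$. Then (24) gives $\mathcal M(0)\le C\delta$.

In general, take a grid of cubes $Q$ with side $\varepsilon^{1/3}$ and centres $x_Q$. By averaging over translations of the grid, we can arrange that the $\varepsilon$-neighbourhood of the faces has $\rho$-mass at most $C\varepsilon^{2/3}$. On each $Q$ set
$$\phi=c_\varepsilon\sqrt\rho\,\min\big(1,\operatorname{dist}(x,\partial Q)/\varepsilon\big)\,e^{iu(x_Q)\cdot x/\varepsilon}.$$
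Then $\phi\in H^1$, and the normalizing constant is $c_\varepsilon=1+O(\varepsilon^{2/3})$. Since $|u-u(x_Q)|\le C\varepsilon^{1/3}$ on $Q$, the first two terms in (24) are $O(\varepsilon^{2/3})$. ∎
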